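\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Recol}{\mathrm{Recol}}
\newcommand{\Recolsm}{\mathrm{Recol}_{\mathrm{sm}}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\Sync}{\mathrm{Sync}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\chk}{\mathrm{chk}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\title[Complexity degrees of recoloring problems]{Complexity degrees of recoloring problems for graph homomorphisms whose codomain is fixed}
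\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hom complex, reconfiguration, square-free graph, reduced walk, polynomial-time degree}

\begin{document}
\begin{abstract}
For a fixed finite simple graph $H$, the $H$-recoloring problem asks whether two given homomorphisms $G\to H$ lie in one connected component of the Hom complex. We determine which complexities this problem can have. Up to polynomial-time equivalence, they are exactly those of the connectivity problems of graphs on binary strings with a polynomial-time adjacency test. In particular, every problem in $\NP$ is equivalent to an $H$-recoloring problem. If $\cP\neq\PSPACE$, then infinitely many intermediate degrees occur, and tractability is an undecidable property of $H$. Unconditionally, there is a graph $H$ whose recoloring distances grow like $n^{\Theta(\log n)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
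\tableofcontents

\section{Introduction}
A \emph{recoloring step} changes a graph homomorphism $G\to H$ at one vertex, so that the result is again a homomorphism. For a fixed finite simple graph $H$, the \emph{$H$-recoloring problem} $\Recol(H)$ asks whether a sequence of such steps joins two given homomorphisms $f,g\colon G\to H$. Equivalently, it asks whether $f$ and $g$ lie in the same component of the Hom complex $\mathrm{Hom}(G,H)$. The problem always belongs to $\PSPACE$. It is in $\cP$ for $H=K_3$ \cite{CHJ11}, and more generally for square-free $H$ \cite{Wro20}. It is $\PSPACE$-complete for $K_k$ with $k\geq4$ \cite{BC09} and for many quadrangulations \cite{LNS20}. Every circular clique falls into one of these two cases \cite{BMMN16}.

Wrochna \cite{Wro20} asked which graphs $H$ fall into which case, and whether there are others. The conjecture that there are no others is stated in \cite{MSS24}. For Boolean constraints such a dichotomy holds, both for the complexity and for the diameter of the components, and its extension to larger domains was raised as a question \cite{GKMP09,Sch14}.

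Here we find all polynomial-time degrees of the problems $\Recol(H)$. A \emph{succinct graph} is an undirected graph $\X$ on the vertex set $\{0,1\}^*$ in which adjacent strings have equal length and adjacency is decidable in polynomial time. Let $\Reach(\X)$ be the problem of deciding whether two given strings are connected in $\X$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
For every succinct graph $\X$, there is a finite connected $3$-colorable simple graph $H$ such that $\Recol(H)$ and $\Reach(\X)$ are equivalent. The graph $H$ can be computed from a Turing machine deciding adjacency in $\X$ and a polynomial bound on its running time.
\end{theorem}

Equivalence refers to polynomial-time conjunctive reductions which also control distances; see Definition~\ref{def:reduction}. The converse of Theorem~\ref{thm:main} is immediate, since encoding the pairs $(G,f)$ as strings turns $\Recol(H)$ into a problem $\Reach(\X)$. So the two families of problems have the same degrees. The same encoding applies to any finite constraint language. Hence every reconfiguration problem for finite-domain constraint satisfaction is equivalent to one for a simple graph. The following consequences are more concrete.

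\begin{theorem}\label{thm:consequences}
In the statements below, $H$ ranges over finite connected $3$-colorable simple graphs.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item For every $L\in\NP$, there is an $H$ such that $L$ and $\Recol(H)$ are polynomial-time Turing equivalent.
\item For every $k\geq1$, some $\Recol(H)$ is $\Sigma_k^{\mathrm p}$-complete and some $\Recol(H)$ is $\Pi_k^{\mathrm p}$-complete.
\item If $\cP\neq\PSPACE$, then there are infinitely many pairwise Turing inequivalent problems $\Recol(H)$ which are neither in $\cP$ nor $\PSPACE$-hard.
\item If $\cP\neq\PSPACE$, then no algorithm decides from $H$ whether $\Recol(H)$ is in $\cP$, even under the promise that it is in $\cP$ or $\PSPACE$-complete.
\item There is an $H$ for which the largest finite recoloring distance between two homomorphisms from an $n$-vertex graph to $H$ is $n^{\Theta(\log n)}$.
\end{enumerate}
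\end{theorem}

By (3), the dichotomy conjecture holds if and only if $\cP=\PSPACE$, and a longer finite list of complexities would not repair it. By (4), no decidable algebraic or topological criterion describes the tractable graphs, unless $\cP=\PSPACE$. By (5), the dichotomy for diameters fails unconditionally.

Let us sketch the proof. It is known how to make the colorings of a cycle simulate a machine \cite{Wro18}. The difficulty lies in the upper bound, because the input $G$ is arbitrary and might compute something other than what was intended. We control this with the idea of Fujii, Kimura and Nozaki \cite{FKN}. For a square-free graph $Q$, they describe the universal cover of a component of $\mathrm{Hom}(G,Q)$ by homomorphisms from $G$ to the graph $\Pi Q$ of reduced walks. A point of this cover is governed by the reduced walk of a single vertex of $G$.

We build a digraph $D$ lying over a square-free graph $Q$, which serves as the finite control of a machine. A recoloring sequence in $D$ then has a \emph{trace} $G\to\Pi Q$, which determines its endpoint. Thus all vertices of $G$ execute the same list of instructions, however $G$ branches. If $G$ wraps nontrivially around $Q$, the list is periodic, and we show that it is short. Otherwise a long list forces all vertices into step with each other. The instructions are chosen so that they then either get stuck quickly or certify that $G$ carries a single tape. Finally, we turn $D$ into an undirected graph.

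\subsection*{Outline of this paper}
Section~\ref{sec:prelim} fixes notation and replaces $\X$ by a rewriting system. Section~\ref{sec:D} defines $Q$ and $D$. Section~\ref{sec:traces} uses traces to pass to colorings in which all vertices are in step, and Section~\ref{sec:sync} determines the components formed by these colorings. In Section~\ref{sec:H} we construct $H$ and prove Theorems~\ref{thm:main} and~\ref{thm:consequences}.

\subsection*{Related work}
The closest works are \cite{FKN} and \cite{Wro20}. From \cite{FKN} we take the graph $\Pi Q$, the description of its edges, and the method of orienting $G$ by a homotopy and shortening one walk at a time. Matsushita \cite{Mat25} independently obtained the main theorem of \cite{FKN} by lifting to covering graphs. The walk of a vertex, and the conjugacy equation that it satisfies, go back to Wrochna \cite{Wro20}. They were extended to digraphs in \cite{LMS25}. In these papers, the walks lie in the codomain itself. Here they lie in a quotient of it, and the fibers carry a computation.

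Simulating string rewriting by colors that record overlapping windows is due to Wrochna \cite{Wro18}. The use of determinism to tame a machine that may also run backwards is due to Lewis and Papadimitriou \cite{LP82}. Instructions acting on all parts of a tape at once resemble the $S$-machines of Sapir, Birget and Rips \cite{SBR02}. The handling of sinks in Section~\ref{sec:H} follows \cite{CHJ11}. For satisfiability, the reduction from arbitrary constraint languages to digraphs is due to Feder and Vardi \cite{FV98}, and universality results for infinite domains are due to Bodirsky and Grohe \cite{BG08}.

\subsection*{Remarks on the scope}
Our graphs $H$ are large, and the results leave room for dichotomies in restricted classes of codomains. We also do not claim that every problem in $\PSPACE$ is equivalent to some $\Reach(\X)$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Graphs and colorings}
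Graphs are simple. Graphs and digraphs are finite, except for succinct graphs, configuration graphs, universal covers and $\Pi Q$. A graph is \emph{square-free} if any two distinct vertices have at most one common neighbor. Walks and connectivity in a digraph ignore directions, unless we say \emph{directed}. We write $\vec C_L$ for the directed cycle on $\mathbb Z/L\mathbb Z$. A digraph is \emph{smooth} if each vertex has an in-neighbor and an out-neighbor. In a smooth digraph, every arc lies on a two-way infinite directed walk.

For a digraph $D$, a \emph{$D$-coloring} of a digraph $G$ is an arc-preserving map $G\to D$. We write $\Recolsm(D)$ for the recoloring problem for $D$-colorings, restricted to connected smooth inputs $G$. Throughout, $n$ is the number of vertices of $G$.

\subsection{Reduced walks and homotopies}
We follow \cite[Sections~3 and~6.2]{FKN}. A walk $(q_0,\dots,q_\ell)$ in a graph $Q$ is \emph{reduced} if $q_i\neq q_{i+2}$ for all $i$. We write $\overline\xi$ for the reduction of a walk $\xi$, $\bullet$ for concatenation, and $\cdot$ for concatenation followed by reduction.

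The vertices of $\Pi Q$ are the reduced walks in $Q$. A walk $\xi$ from $p$ to $q$ is adjacent to a walk $\eta$ from $p'$ to $q'$ if $pp'$ and $qq'$ are edges and $\eta=(p',p)\cdot\xi\cdot(q,q')$. A \emph{homotopy} from $\varphi\colon G\to Q$ to $\psi\colon G\to Q$ is a homomorphism $h\colon G\to\Pi Q$ such that each $h(v)$ leads from $\varphi(v)$ to $\psi(v)$. By induction on the length of a walk $\omega$ from $u$ to $v$,
\begin{equation}\label{eq:homotopy}
h(v)=\overline{\varphi(\omega)}^{\,-1}\cdot h(u)\cdot\overline{\psi(\omega)}.
\end{equation}

Let $G$ and $Q$ be connected, and let the tree $\widetilde Q$ be the universal cover of $Q$. We call $\varphi$ \emph{inessential} if the image of every closed walk reduces to length $0$. Then $\varphi$ lifts to $\widetilde Q$, and a lift is determined by its value at one vertex. If $\varphi$ is \emph{essential}, that is, not inessential, then a spanning tree of $G$ yields a witnessing closed walk of length at most $2n$ at any prescribed vertex.

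A closed walk $\eta$ of positive length is \emph{cyclically reduced} if $\eta\bullet\eta$ is reduced. We use the following standard fact.

\begin{lemma}\label{lem:conjugate}
If $\eta$ and $\zeta^{-1}\cdot\eta\cdot\zeta$ are cyclically reduced and $\zeta$ is reduced, then $\zeta$ is an initial segment of a power of $\eta$ or of $\eta^{-1}$.
\end{lemma}
\begin{proof}
Both ends of a lift of $\zeta$ to $\widetilde Q$ lie on the axis of the deck transformation defined by $\eta$. Hence so does the whole lift.
\end{proof}

\subsection{Reductions}
An instance $I$ of any of our problems specifies two vertices of some graph. Let $\dist(I)\in\mathbb N\cup\{\infty\}$ be their distance.

\begin{definition}\label{def:reduction}
We write $A\preceq B$ if a polynomial-time algorithm does the following on each instance $I$ of $A$. Either it correctly reports that $\dist(I)=\infty$, or it outputs a possibly empty list of instances $J_1,\dots,J_r$ of $B$. In the second case, $\dist(I)$ is finite if and only if all $\dist(J_i)$ are finite, and
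\[
\dist(I)\leq |I|^{O(1)}\Bigl(1+\sum_i\dist(J_i)\Bigr).
\]
We call $A$ and $B$ \emph{equivalent} if $A\preceq B$ and $B\preceq A$.
\end{definition}

The relation $\preceq$ is transitive. Instances of $\Recol(H)$ can be combined by disjoint union. So $A\preceq\Recol(H)$ gives a many-one reduction, provided that $\Recol(H)$ has a negative instance.

\subsection{Simplification}
We now pass from succinct graphs to a more local model.

\begin{definition}
A \emph{rewriting system} $T$ consists of disjoint finite sets $\Sigma$ and $\Sigma^\bullet$ of \emph{plain} and \emph{marked} letters, and a finite nonempty set of \emph{rules} $(\rho,\rho')$. Each rule has the form $(\alpha,\alpha')$ or $(\alpha a,a'\alpha')$, with $\alpha,\alpha'\in\Sigma^\bullet$ and $a,a'\in\Sigma$. A rule may be declared \emph{left-anchored} or \emph{right-anchored}.

A \emph{configuration} is a word with exactly one marked letter. A rule \emph{transforms} a configuration $y\rho z$ into $y\rho'z$, where $y$ must be empty if the rule is left-anchored and $z$ must be empty if it is right-anchored. Let $\Reach(T)$ be the connectivity problem of the resulting undirected graph on all configurations.
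\end{definition}

\begin{proposition}\label{prop:rewriting}
For every succinct graph $\X$, one can construct a rewriting system $T$ such that $\Reach(T)$ and $\Reach(\X)$ are equivalent.
\end{proposition}
\begin{proof}
A rewriting system can express a Turing machine that works on a tape of fixed length $m$ and recognizes the first and last cells. The marked letter is the scanned cell together with the state. A move to the right is a rule of length two, and a move to the left is the reverse of such a rule. A transition without a move is a rule of length one, possibly anchored. So it suffices to describe a machine.

Let $N$ be a deterministic one-tape machine deciding adjacency of $x,y\in\{0,1\}^k$ from the input $(x_1,y_1)\cdots(x_k,y_k)$, in polynomial time $p(k)\geq k$. By a standard simulation, we may assume that $N$ is \emph{oblivious}: its head movements and running time depend only on $k$.

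Our machine has a \emph{vertex track} over $\{0,1,\square\}$, a \emph{work track}, and binary \emph{guess}, \emph{clock} and \emph{bookmark tracks}. Write the vertex track as $xz$, where $x$ is its longest binary prefix, and let $y$ consist of the first $|x|$ guess bits. There are four phases.
\begin{itemize}
\item[(E)] In the \emph{editing} state, the head moves freely and changes all tracks arbitrarily, except the vertex track. On the first cell, it may \emph{start}, that is, enter (I).
\item[(I)] The head sweeps to the last cell and back, and enters (S). On the way, it fills the work track with the input $(x,y)$ of $N$ followed by blanks, the clock track with ones, and the bookmark track with zeros.
\item[(S)] The machine simulates $N$ on the work track. Before each step of $N$, it sets a bookmark, walks right to the first clock bit $1$, resets that bit, walks left to the first bookmark, and clears it. It halts if $N$ rejects or if the head would leave the tape.
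\item[(C)] If $N$ accepts, the head goes to the first cell, overwrites $x$ by $y$ in one sweep, and enters the editing state.
\end{itemize}
Outside (E), the machine is deterministic. Each round of (S) takes $O(m)$ steps and uses up a clock bit. Hence, from \emph{any} configuration $w$, the machine halts or reaches an editing configuration within $O(m^2)$ steps. Call this endpoint the \emph{root} of $w$, so that an editing configuration is its own root. Let $X(w)$ be the vertex track of the root.

Call $(k,m)$ \emph{sufficient} if the simulation following a start with $|x|=k$ reaches the end of the computation of $N$. By obliviousness, this does not depend on $x$ and $y$. It can be tested in polynomial time, and it holds for $m\geq2p(k)+2$. If $(k,m)$ is sufficient and $xy$ is an edge of $\X$, then the run following a start ends in an editing configuration with vertex track $yz$. Otherwise it halts with the vertex and guess tracks unchanged.

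Call a root \emph{attached} if it is an editing configuration or the end of a run following a start. This can be tested in polynomial time, because the end of such a run depends only on the vertex and guess tracks. The component of an unattached root consists of the configurations with that root.

Configurations with attached roots and the same value of $X$ are within distance $O(m^2)$ of each other. The only transitions that change $X$ are starts, which replace $xz$ by $yz$ for an edge $xy$. Therefore two configurations with attached roots and different values of $X$ are connected exactly when these values are $xz$ and $x'z$, the pair $(|x|,m)$ is sufficient, and $x$ and $x'$ are connected in $\X$. If $x$ and $x'$ have distance $d$, then the configurations have distance between $d$ and $O(m^2d)$. This gives $\Reach(T)\preceq\Reach(\X)$. For the converse, send $x\in\{0,1\}^k$ to an editing configuration with vertex track $x\square^{m-k}$, where $m=2p(k)+2$.
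\end{proof}

Until the end of Section~\ref{sec:sync}, we fix a rewriting system $T$. Implicit constants may depend on $T$.

\section{The digraph $D$ over a square-free graph $Q$}\label{sec:D}
This section defines the codomain that simulates $T$. Letters will stay at their vertices of $G$, while heads travel along the arcs.

\subsection{The graph $Q$}
Put $\Gamma=\Sigma\sqcup\Sigma^\bullet\sqcup\{\#\}$. A \emph{cell} is a pair $(b,x)\in\{0,1\}\times\Gamma$, where $b=1$ indicates a \emph{head}. We use the following partial injections of the set of cells, all of which preserve $b$.
\begin{itemize}
\item For $a,a'\neq\#$, the map $[a,a']$ sends $(1,a)$ to $(1,a')$ and fixes every $(0,x)$. It is undefined elsewhere.
\item The map $\chk$ fixes $(1,\#)$ and every $(0,x)$ with $x\neq\#$. It is undefined elsewhere.
\end{itemize}

Define a labeled directed multigraph $\Omega$, whose vertices we call \emph{nodes}. It has one node called the \emph{hub}. For each rule $r=(\rho,\rho')$, it has nodes $r^-$ and $r^+$, together with:
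\begin{itemize}
\item an arc from the hub to $r^-$ and an arc from $r^+$ to the hub, both labeled $\chk$;
\item a directed path of length $|\rho|$ from $r^-$ to $r^+$, whose $i$-th arc is labeled $[\rho_i,\rho'_i]$;
\item for each $a\in\Sigma$, a loop at $r^-$ labeled $[a,a]$, unless $r$ is left-anchored;
\item for each $a\in\Sigma$, a loop at $r^+$ labeled $[a,a]$, unless $r$ is right-anchored.
\end{itemize}
An arc is \emph{moving} unless it enters the hub.

Let $Q$ be the graph obtained by replacing every arc of $\Omega$ by a path of six edges. The second edge of this path carries the label of the arc. The fourth edge is a \emph{shift edge} if the arc is moving. All other edges are \emph{idle}. Then $Q$ is connected, simple, bipartite and square-free, and no two non-idle edges meet.

Let $qq'$ be an edge of $Q$. If it is labeled, let $\phi_{qq'}$ be the label or its inverse, according as $(q,q')$ follows or opposes the original arc. Otherwise let $\phi_{qq'}$ be the identity. Similarly, put $\sh(q,q')=1$ or $-1$ on a shift edge, and $\sh(q,q')=0$ on all other edges.

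\subsection{The digraph $D$}
\begin{definition}
The vertices of $D$ are the triples $(q,\beta,x)$ with
\[
q\in V(Q),\qquad \beta=(\beta_{-1},\beta_0,\beta_1,\beta_2)\in\{0,1\}^4,\qquad x=(x_0,x_1)\in\Gamma^2.
\]
There is an arc from $(q,\beta,x)$ to $(q',\beta',x')$ if $qq'\in E(Q)$ and
\begin{equation}\label{eq:arc}
\beta'_i=\beta_{i+1-\sh(q,q')},\qquad \phi_{qq'}(\beta_1,x_1)=(\beta_1,x'_0).
\end{equation}
The first equation is required whenever both indices lie in $\{-1,0,1,2\}$. We put $\tau(q,\beta,x)=q$, and say that a vertex with this color \emph{lies over} $q$.
\end{definition}

For a $D$-coloring $f$, the map $\tau f$ is a homomorphism from the underlying graph of $G$ to $Q$. In particular, $G$ is bipartite.

\begin{lemma}\label{lem:unique}
In a $D$-coloring $f$ of a smooth digraph, the color of a vertex $v$ is determined by $\tau f(v)$ and the colors of the neighbors of $v$.
\end{lemma}
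\begin{proof}
By \eqref{eq:arc}, an in-neighbor determines $\beta_{-1}$, $\beta_0$ and $x_0$. An out-neighbor determines $\beta_1$ and $\beta_2$, and then $x_1$, because the maps $\phi_{qq'}$ are injective.
\end{proof}

\begin{definition}
A $D$-coloring $f$ of a connected smooth digraph is \emph{synchronous} if the image of $\tau f$ is a single edge. A \emph{synchronous step} passes from one synchronous coloring to another by recoloring all vertices on one side of the bipartition. Let $\Sync(D)$ be the connectivity problem for synchronous colorings under synchronous steps.
\end{definition}

Each side is an independent set, so a synchronous step can be carried out by at most $n$ recoloring steps.

\section{Traces of recoloring sequences}\label{sec:traces}
In this section, $G$ is a connected smooth digraph. Our goal is the following reduction.

\begin{theorem}\label{thm:traces}
We have $\Recolsm(D)\preceq\Sync(D)$. Moreover, two synchronous colorings joined by $d$ recoloring steps are joined by at most $d$ synchronous steps.
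\end{theorem}

\subsection{Straight sequences}
Suppose that a step recolors $v$. By Lemma~\ref{lem:unique}, it moves $v$ from some $q$ to some $q''\neq q$. As $Q$ is square-free, all neighbors of $v$ lie over the unique common neighbor $q'$ of $q$ and $q''$. We call $q'$ the \emph{midpoint} of the step.

Given a recoloring sequence, concatenate the walks $(q,q',q'')$ of the steps at $v$. This gives a walk $h(v)=(h_0(v),\dots,h_{\ell_v}(v))$ of even length $\ell_v$. We call $h$ the \emph{trace} of the sequence, and call the sequence \emph{straight} if every $h(v)$ is reduced. For even $j$, let $c(v,j)$ be the color of $v$ after $j/2$ of its steps. It lies over $h_j(v)$.

\begin{lemma}\label{lem:straight}
Every shortest recoloring sequence is straight.
\end{lemma}
\begin{proof}
Otherwise, two consecutive steps of some vertex $v$ have the same midpoint. Choose such a pair of steps as close together as possible. Suppose that a neighbor $u$ of $v$ moves between them. Since $u$ lies over the same vertex of $Q$ at both times, it moves at least twice. All these steps have the position of $v$ as their midpoint, which contradicts our choice. So no neighbor moves, and the two steps can be merged or canceled. This shortens the sequence.
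\end{proof}

Consider a straight sequence from $f$ to $g$, and adjacent vertices $u$ and $v$. Consecutive steps of $v$ have different midpoints, so $u$ moves between them, and vice versa. Thus the steps of $u$ and $v$ alternate. We say that $u$ \emph{leads} $v$ if the first of these steps belongs to $u$. In that case,
\begin{equation}\label{eq:lead}
\ell_u-\ell_v\in\{0,2\},\qquad h_{j+1}(u)=h_j(v)\ \text{ whenever both sides are defined}.
\end{equation}
Moreover, the colors $c(u,j)$ and $c(v,j')$ are present simultaneously whenever $j-j'\in\{0,2\}$.

By \eqref{eq:lead}, the walks $h(u)$ and $h(v)$ are adjacent in $\Pi Q$; these are the types (A2) and (A3) of \cite[Section~3.2]{FKN}. They are also adjacent if neither vertex moves. Hence \emph{the trace is a homotopy from $\tau f$ to $\tau g$}.

\begin{definition}
A \emph{cut} of a straight sequence is a family of even integers $0\leq j_v\leq\ell_v$ such that $j_u-j_v\in\{0,2\}$ whenever $u$ leads $v$.
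\end{definition}

\begin{lemma}\label{lem:cut}
Given a pointwise increasing chain of cuts, the steps can be reordered so that the sequence passes through the coloring $v\mapsto c(v,j_v)$ of each cut in turn.
\end{lemma}
\begin{proof}
For a cut, consider the set consisting of the first $j_v/2$ steps of every vertex $v$. With each step, it contains all earlier steps of the same vertex and of its neighbors. Consecutive steps at distinct non-adjacent vertices commute, so this set can be moved to the front. Repeat for the successive cuts.
\end{proof}

\begin{lemma}[{Cf.~\cite[Section~5.1]{FKN}}]\label{lem:test}
Let $f$ be a $D$-coloring, and let $h$ be a family of reduced walks $h(v)$ of even length starting at $\tau f(v)$. In polynomial time, one can decide whether $h$ is the trace of a sequence starting at $f$. If it is, the last coloring of the sequence is unique and can be computed.
\end{lemma}
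\begin{proof}
Repeat the following until all walks have length $0$. Choose $v$ with $\ell_v\geq2$ all of whose neighbors lie over $h_1(v)$. Give $v$ a color over $h_2(v)$ compatible with its neighbors, which is unique by Lemma~\ref{lem:unique}. Then delete the first two edges of $h(v)$. Reject if there is no such vertex or no such color.

If the procedure finishes, it has produced a sequence with trace $h$. Conversely, suppose that such a sequence exists. Its first step shows that a suitable vertex exists. Any suitable $v$ leads all its neighbors: if $u$ led $v$, then $h_1(v)=h_2(u)\neq h_0(u)$ by \eqref{eq:lead}. By Lemma~\ref{lem:cut}, the first step of $v$ can be moved to the front. By induction, the procedure finishes at the last coloring of the sequence.
\end{proof}

\subsection{Periodic traces are short}
\begin{proposition}\label{prop:periodic}
There is a constant $C$ with the following property. Let $h$ be the trace of a shortest recoloring sequence from $f$ to $g$, and let $o\in V(G)$. Suppose that $h(o)$, after deleting $2n$ edges at each end, has an even period $p\leq2n$. Then $\ell_o\leq Cn^2$.
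\end{proposition}
\begin{proof}
Suppose that $\ell=\ell_o>Cn^2$, with $C$ large. By \eqref{eq:lead}, every $\ell_v$ is at least $\ell-2n$, and every edge has a leader. Away from their ends, all $h(v)$ agree with $h(o)$ up to a shift of indices by at most $n$. Call an index \emph{central} if it is within $\ell/20$ of $\ell/2$. Put
\[
\sigma_v(j)=\sum_{t<j}\sh\bigl(h_t(v),h_{t+1}(v)\bigr).
\]
On central indices, every $h(v)$ has period $p$, and $\sigma_v(j+p)=\sigma_v(j)+d$ with $d$ independent of $v$ and $j$. We will show that the colors are periodic too.

\emph{Step 1: the head bits depend only on the net shift.} Fix $u\in V(G)$ and a directed walk $(v_k)_{k\in\mathbb Z}$ with $v_0=u$. Put $\delta_0=0$. Let $\delta_{k+1}=\delta_k-1$ if $v_k$ leads $v_{k+1}$, and $\delta_{k+1}=\delta_k+1$ otherwise. For $|k|\leq\ell/5$, $|t-\ell/2|\leq\ell/15$ and $t\equiv k\pmod 2$, put
\[
Y(k,t)=c(v_k,t+\delta_k).
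\]
By \eqref{eq:lead}, this color lies over $h_t(u)$, and $D$ has arcs from $Y(k,t)$ to $Y(k+1,t\pm1)$. Give the bit $\beta_i$ of $Y(k,t)$ the \emph{tag} $k+i-\sigma_u(t)$. Then \eqref{eq:arc} says that bits with equal tags agree along these arcs.

At a given time $t$, a given tag occurs for exactly two values of $k$. At times $t$ and $t+1$ together, these four values are consecutive integers, so the corresponding points are connected by arcs. Hence any two bits with the same tag at $k\in\{0,1\}$ agree. The connecting points have $|k|\leq 2\ell/15+5$, so they are within range.

Taking $k=0$, we see that for central even $j$, the bit $\beta_i$ of $c(u,j)$ depends only on $u$ and $i-\sigma_u(j)$. Denote it by $B_u(i-\sigma_u(j))$. Taking $k=1$ and $v=v_1$, we have $\sigma_v(t+\delta_1)=\sigma_u(t)-\sh(\tau f(u),\tau f(v))$. Therefore, for every arc $u\to v$,
\begin{equation}\label{eq:transport}
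B_v(\lambda)=B_u\bigl(\lambda+\kappa(u,v)\bigr),\qquad \kappa(u,v)=1-\sh\bigl(\tau f(u),\tau f(v)\bigr),
\end{equation}
whenever both sides are defined.

\emph{Step 2: the head bits are periodic.} We find a multiple $P\leq4n^2$ of $p$ which is a period of the head bits of every vertex, on the indices within $\ell/40$ of $\ell/2$. If $d=0$, take $P=p$.

Let $d\neq0$, and fix a directed cycle in $G$. The sum $W$ of $\kappa$ along it is at most $2n$. It is positive, because $\kappa\in\{0,1,2\}$ and the value $0$ cannot occur on two consecutive arcs. For any vertex $v$, walk from $v$ to the cycle, go around it, and return the same way. Applying \eqref{eq:transport} along this walk gives $B_v(\lambda)=B_v(\lambda+W)$, provided that all terms are defined.

The arguments that occur are within $4n$ of $\lambda$. The domain of each $B_u$ is an interval, and $|\sigma_u(j)-\sigma_v(j)|\leq2n$. Going from distance $\ell/40$ to distance $\ell/20$ from $\ell/2$ adds about $\ell/(40p)\geq Cn/80$ periods at each end. Since $d\neq0$, each period extends the domain by at least one. So, for large $C$, all terms are defined when $\lambda$ comes from an index within $\ell/40$ of $\ell/2$. As $\sigma_v(j+pW)=\sigma_v(j)+dW$, we can take $P=pW$.

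\emph{Step 3: the letters are periodic.} The colors $c(v,j)$ and $c(v,j+2)$ are compatible with a common color of an out-neighbor of $v$. By \eqref{eq:arc}, their letters $x_1$ are related by a partial injection of $\Gamma$. This injection depends only on $h_j(v),h_{j+1}(v),h_{j+2}(v)$ and the head bits of the two colors. Using an in-neighbor, the same holds for $x_0$.

Fix an even $j$ nearest to $\ell/2$. By Step 2, each letter of $v$ at the indices $j,j+P,j+2P,\dots$ is obtained by iterating one partial injection of $\Gamma$. Hence $c(v,j+|\Gamma|!\,P)=c(v,j)$ for all $v$. For large $C$, all these indices are within $\ell/40$ of $\ell/2$.

The constant families $j$ and $j+|\Gamma|!\,P$ are cuts. By Lemma~\ref{lem:cut}, the sequence can be reordered so that it visits one coloring twice. So it was not shortest.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:traces}}
Let $f$ and $g$ be $D$-colorings of $G$. Whenever they are connected, let $h$ be the trace of a shortest sequence from $f$ to $g$.

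\emph{The essential case.} Suppose that one of $\tau f$ and $\tau g$, say $\tau f$, is essential. Choose a closed walk $\omega$ of length at most $2n$ at a vertex $o$, such that $\overline{\tau f(\omega)}$ has positive length. If $\overline{\tau g(\omega)}$ has length $0$, then we reject by \eqref{eq:homotopy}. Otherwise write
\[
\overline{\tau f(\omega)}=\mu\bullet\eta\bullet\mu^{-1},\qquad \overline{\tau g(\omega)}=\mu'\bullet\eta'\bullet\mu'^{-1},
\]
with $\eta$ and $\eta'$ cyclically reduced. By \eqref{eq:homotopy} and Lemma~\ref{lem:conjugate}, we have $h(o)=\mu\cdot\zeta\cdot\mu'^{-1}$, where $\zeta$ is an initial segment of a power of $\eta^{\pm1}$. The length of $\eta$ is even because $Q$ is bipartite. So Proposition~\ref{prop:periodic} gives $\ell_o=O(n^2)$.

This leaves $O(n^2)$ candidates for $\zeta$, and each determines $h$ by \eqref{eq:homotopy}. We test them all by Lemma~\ref{lem:test}. This decides the instance, and a finite distance is polynomial in $n$.

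\emph{The inessential case.} Suppose that both maps are inessential, and fix a lift $\tilde f\colon G\to\widetilde Q$ of $\tau f$. Lift each $h(v)$ to a geodesic starting at $\tilde f(v)$. Its endpoints $\tilde g(v)$ form a lift of $\tau g$. If $u$ leads $v$, then by \eqref{eq:lead} the lifts of $h(u)$ and $h(v)$ lie on a common geodesic, with indices differing by one. Consequently:
\begin{itemize}
\item[$(*)$] Suppose that $e$ is an edge of $\widetilde Q$, and that the lift of each $h(v)$ visits an endpoint of $e$ at an even index $j_v$. Then $(j_v)$ is a cut, and its coloring is synchronous.
\end{itemize}
Indeed, adjacent vertices of $G$ visit different endpoints of $e$, by parity.

The sets $\tilde f(G)$ and $\tilde g(G)$ span subtrees of $\widetilde Q$. At most $n^2$ lifts of $\tau g$ meet $\tilde f(G)$, and each determines a candidate for $h$. We test these by Lemma~\ref{lem:test}, and accept if one leads to $g$.

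Suppose that none does, although $f$ and $g$ are connected. Then the two subtrees are disjoint. Every lifted $h(v)$ traverses the first edge $e$ of the path between them, so $(*)$ applies to $e$. Only $O(n)$ edges of $\widetilde Q$ meet $\tilde f(G)$. For each of them, we test the family of geodesics of even length from the points $\tilde f(v)$ to its endpoints. One of these tests produces a synchronous coloring $f'$ at polynomial distance from $f$. Symmetrically, we find a synchronous $g'$ at polynomial distance from $g$.

The algorithm therefore rejects if either search fails, and otherwise outputs $(f',g')$. Its correctness follows from the second assertion of the theorem, which we now prove.

Let $f$ and $g$ be synchronous and connected. Then $\tilde f(G)$ and $\tilde g(G)$ are edges. Let $e_0,\dots,e_r$ be the consecutive edges of the geodesic that begins with the first and ends with the second. By $(*)$, each $e_i$ defines a cut, and these cuts form a chain. By Lemma~\ref{lem:cut}, their colorings are joined by $r$ synchronous steps. Each of these contains at least one step of the original sequence. \qed

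\section{The components of synchronous colorings}\label{sec:sync}
This section shows that synchronous colorings simulate $T$ and nothing more.

\begin{theorem}\label{thm:sync}
We have $\Sync(D)\preceq\Reach(T)$. Conversely, from configurations $w$ and $w'$ of length $L-1$, one can compute in polynomial time two synchronous colorings of $\vec C_{6L}$ with the following property. They are connected by synchronous steps if and only if $w$ and $w'$ are connected, and their distance is at least that of $w$ and $w'$.
\end{theorem}

Fix a connected smooth bipartite digraph $G$. Synchronous steps keep each side of $G$ over the same side of $Q$. We reject instances whose two colorings differ in this respect, and regard the matching of the sides as fixed.

\subsection{Tapes and states}
Let $\theta=(b,x)$ assign a cell to every vertex of $G$. We call $\theta$ a \emph{tape} if, for every vertex $v$, the \emph{window}
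\[
\bigl((b(v_{-1}),b(v_0),b(v_1),b(v_2)),\ (x(v_0),x(v_1))\bigr)
\]
is the same for all directed walks $(v_{-1},v_0,v_1,v_2)$ with $v_0=v$. A tape $(b^+,x^+)$ is the \emph{shift} of $(b,x)$ if $x^+=x$ and $b^+(v)=b(u)$ for every arc $u\to v$. The \emph{operation} of a shift edge is the shift, and that of a labeled edge applies its label to every cell. Since $G$ is smooth, all operations are partial injections of the set of tapes.

\begin{lemma}\label{lem:tapes}
\leavevmode
\begin{enumerate}[label=\emph{(\arabic*)}]
\item Taking windows gives a bijection from tapes to synchronous colorings over any given idle edge.
\item Colorings over two idle edges sharing one vertex differ by a synchronous step if and only if they have the same tape.
\item Let $e^-,e,e^+$ be consecutive edges along an arc of $\Omega$, with $e$ non-idle. Colorings over $e^-$ and $e^+$ with tapes $\theta$ and $\theta^+$ have a common neighbor over $e$ if and only if the operation of $e$ sends $\theta$ to $\theta^+$.
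\end{enumerate}
\end{lemma}
\begin{proof}
Over an idle edge, \eqref{eq:arc} reads $\beta'_i=\beta_{i+1}$ and $x'_0=x_1$. These equations say precisely that the colors are the windows of the tape $v\mapsto(\beta_0,x_0)$. This gives (1). The windows on one side of $G$ determine the tape, which gives (2).

For (3), write $e=qq'$, with $q\in e^-$. The only possible common neighbor uses the windows of $\theta$ over $q$ and those of $\theta^+$ over $q'$. Apply \eqref{eq:arc} to an arc $u\to v$. If $e$ is labeled, we find that its label sends $\theta(v)$ to $\theta^+(v)$. If $e$ is a shift edge, we find $x^+(v)=x(v)$ and $b^+(v)=b(u)$. For the last equation, take $i=0$ if $u$ lies over $q$, and $i=-1$ otherwise. Conversely, if the operation sends $\theta$ to $\theta^+$, then all equations in \eqref{eq:arc} hold, as one sees on a directed walk through $u\to v$.
\end{proof}

Define a directed multigraph $\St$ as follows. Its vertices, called \emph{states}, are the pairs $(\nu,\theta)$ of a node and a tape. An arc of $\Omega$ from $\nu$ to $\nu'$ gives an arc from $(\nu,\theta)$ to $(\nu',\theta')$ if $\theta'$ arises from $\theta$ by applying the label to every cell and then, if the arc is moving, shifting.

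By Lemma~\ref{lem:tapes}, a state corresponds to a clique of synchronous colorings over the edges at $\nu$. An arc of $\St$ corresponds to a path of five synchronous steps. By Lemma~\ref{lem:unique}, a coloring over one of the four inner edges of a subdivided arc has at most one neighbor in each direction. So it lies on such a path, on a dead end of length at most four, or in a component with at most four colorings. It therefore suffices to study connectivity in $\St$, where distances differ only by a constant factor and an additive constant.

A state is \emph{active} if its tape has a head. Activity is constant on each component of $\St$. On an inactive component, the tape never changes, so such a component has $O(1)$ states.

\begin{lemma}\label{lem:paths}
Every active state outside the hub has in-degree and out-degree at most one. The directed paths and cycles induced by these states have $O(n)$ vertices.
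\end{lemma}
\begin{proof}
The arcs leaving a node other than the hub require different letters under a head. The arcs entering such a node are moving, and they leave behind different letters, which can be read at an in-neighbor of any head. Since operations are injective, the first claim follows.

A directed path avoiding the hub uses at most two arcs that do not come from loops of $\Omega$. Along a loop, only the heads move. Suppose that $3n$ consecutive arcs come from loops, and let $b_0,\dots,b_{3n}$ be the head functions. Then $b_{t+1}(v)=b_t(u)$ for every arc $u\to v$. Take a directed cycle of $G$, of length $p\leq n$. Walking from any vertex $v$ to this cycle, around it, and back gives $b_n(v)=b_{n+p}(v)$. So a state repeats, and the induced component is a cycle of length at most $n$.
\end{proof}

\subsection{Passes}
A \emph{pass} is a directed walk of positive length through active states which meets the hub exactly at its two ends.

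Let $w=w_1\cdots w_{L-1}$ be a configuration, and let $\chi\colon G\to\vec C_L$ be a homomorphism. Define $[w,\chi]$ to be the state at the hub whose cell at $v$ is $(1,\#)$ if $\chi(v)=0$, and $(0,w_{\chi(v)})$ otherwise. This state determines $\chi$ and $w$. Indeed, it determines $Z=\chi^{-1}(0)$, and $L$ is the least positive length of a directed walk from $Z$ to $Z$.

\begin{lemma}\label{lem:pass}
There is a pass from one state to another if and only if they are of the form $[w,\chi]$ and $[w',\chi]$, where some rule transforms $w$ into $w'$. Every pass has length at most $n+1$.
\end{lemma}
\begin{proof}
Every assignment of cells pulled back along $\chi$ is a tape. So an application of a rule $r$ gives a pass through $r^-$ and $r^+$, during which the heads go once around $\vec C_L$.

Conversely, consider a pass with $L$ moving arcs. Its labels are
\[
\chk,\ [w_1,w'_1],\ \dots,\ [w_{L-1},w'_{L-1}],\ \chk,
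\]
and by the shape of $\Omega$, some rule transforms $w$ into $w'$. No operation creates or erases $\#$, so the set $Z$ of vertices carrying $\#$ is constant. Let $b_j$ be the head function after $j$ shifts. By the two checks, both $b_0$ and $b_L$ are the indicator function of $Z$. In particular, $Z$ is nonempty. Put
\[
J(v)=\{\,j\in\mathbb Z/L\mathbb Z\mid b_j(v)=1\,\}.
\]
Then $J(v)=J(u)+1$ for every arc $u\to v$. For $0<j<L$, all heads read $w_j\neq\#$ after the $j$-th shift. So $J(v)=\{0\}$ for $v\in Z$.

Since $G$ is connected, every $J(v)$ is a singleton $\{\chi(v)\}$, and $\chi$ is a homomorphism to $\vec C_L$. A vertex with $\chi(v)=j\neq0$ is visited by a head exactly once, and its letter is then changed from $w_j$ to $w'_j$. Hence the pass leads from $[w,\chi]$ to $[w',\chi]$. Finally, $\chi$ is surjective, so $L\leq n$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:sync}}
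By Lemma~\ref{lem:paths}, any two active hub states in one component are joined by a chain of passes, traversed in either direction. Lemma~\ref{lem:pass} therefore shows that $[w,\chi]$ and $[w',\chi']$ are connected if and only if $\chi=\chi'$ and $w$ is connected to $w'$. If $w$ and $w'$ have distance $d$, then the states have distance between $d$ and $(n+1)d$. Taking $G=\vec C_{6L}$, with $\chi$ the reduction modulo $L$, proves the second assertion.

For the first assertion, start from any active state and follow its path in both directions. If we reach a hub state, follow the $O(1)$ paths incident with it. By Lemma~\ref{lem:paths}, this visits $O(n)$ states. Either we have seen the entire component, or we have found a pass, and hence a state $[w,\chi]$ within distance $O(n)$. An inactive component can always be explored entirely.

Do this for both given states. If either component has been explored entirely, the instance is decided, and a finite distance is $O(n)$. Otherwise we have found $[w,\chi]$ and $[w',\chi']$. We reject if $\chi\neq\chi'$, and output $(w,w')$ if $\chi=\chi'$. \qed

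\section{The undirected codomain $H$}\label{sec:H}
It remains to remove the directions and the smoothness assumption.

\begin{theorem}\label{thm:undirected}
From a finite digraph $D$, one can construct a connected $3$-colorable graph $H$ containing a triangle, such that $\Recol(H)\preceq\Recolsm(D)$. Moreover, the $D$-colorings of a directed cycle of length divisible by $3$ can be converted into $H$-colorings of the underlying cycle, preserving all recoloring distances.
\end{theorem}

We use the following theorem of Cereceda, van den Heuvel and Johnson \cite{CHJ11}: $\Recol(K_3)$ is in $\cP$, and two connected $3$-colorings of an $n$-vertex graph have distance $O(n^2)$.

\subsection{The graph $H$}
The vertices of $H$ are the pairs $(y,i)\in V(D)\times\mathbb Z/3\mathbb Z$, together with three \emph{wild} vertices $*_0,*_1,*_2$. Both $(y,i)$ and $*_i$ have \emph{level} $i$. Join $(y,i)$ to $(y',i+1)$ for every arc $y\to y'$ of $D$, and join $*_i$ to every vertex of level $i+1$. Then $H$ is connected, the wild vertices form a triangle, and $\lev\colon H\to K_3$ is a homomorphism.

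A $3$-coloring orients each edge from color $i$ to color $i+1$. A recoloring step turns a source into a sink or a sink into a source. In particular, a vertex on a directed cycle never moves.

\begin{lemma}[{Cf.~\cite{CHJ11}}]\label{lem:sinkless}
If two $3$-colorings without sinks are joined by a recoloring sequence, then they are equal.
\end{lemma}
\begin{proof}
Let $d(v)$ be the number of times $v$ changes from a source to a sink, minus the number of opposite changes. For an edge $uv$, put $\epsilon(u,v)=1$ if it points to $v$ in the first coloring, and $\epsilon(u,v)=-1$ otherwise. Define $\epsilon'$ in the same way for the second coloring. Then
\[
\epsilon'(u,v)=\epsilon(u,v)+2d(v)-2d(u).
\]
Let $d(u)$ be maximal. There is a $v$ with $\epsilon'(u,v)=1$, and this forces $d(v)=d(u)$ and $\epsilon(u,v)=1$. Continuing in this way, we find a directed cycle on which $d$ is maximal. Its vertices never move, so $\max d=0$. By symmetry $\min d=0$, and the colorings agree.
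\end{proof}

\subsection{The proof of Theorem~\ref{thm:undirected}}
We may assume that the input graph $G$ is connected and has an edge. Given $f\colon G\to H$, orient $G$ by $\lev\circ f$, and call a vertex \emph{wild} if its color is wild. All in-neighbors of a wild vertex are wild. Let $F(f)$ be the largest set of non-wild vertices that induces a smooth subdigraph. It is found by repeatedly deleting sources and sinks from the non-wild part. On $F(f)$, the map $f$ gives a $D$-coloring.

We claim that $f$ and $g$ are connected if and only if the following conditions hold:
\begin{enumerate}[label=(\alph*)]
\item the $3$-colorings $\lev\circ f$ and $\lev\circ g$ are connected;
\item $F(f)=F(g)=:F$, and the levels of $f$ and $g$ agree on $F$;
\item the two $D$-colorings of $G[F]$ are connected.
\end{enumerate}

A vertex of $F(f)$ has neighbors on both other levels and has a non-wild in-neighbor. So a recoloring step neither changes its level nor makes it wild. Thus $F$ cannot shrink in a step, and by reversibility it is invariant. This proves that the conditions are necessary.

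For sufficiency, we use two kinds of steps.
\begin{itemize}
\item A non-wild vertex of level $i$ with no non-wild in-neighbor can be recolored $*_i$.
\item A sink of level $i$ can be recolored $*_{i-2}$, after which it is a source.
\end{itemize}
Neither kind applies to a vertex of $F$.

If $F$ is empty, steps of the first kind make all vertices wild. The wild vertices of $H$ form a triangle, so (a) then joins $f$ to $g$ in $O(n^2)$ steps.

If $F$ is nonempty, apply steps of the second kind as long as possible. Between two such steps at a vertex, each of its neighbors moves. So a vertex moves at most as often as its distance from $F$, and after at most $n^2$ steps there is no sink. Next apply steps of the first kind as long as possible. Now every non-wild vertex has a non-wild in-neighbor. It also has an out-neighbor, which must be non-wild. Hence the non-wild vertices are exactly those of $F$.

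Do this for both $f$ and $g$. By (a) and Lemma~\ref{lem:sinkless}, the resulting colorings have the same levels, so they agree outside $F$. Every edge between $F$ and its complement points from a wild vertex into $F$. Such an edge does not restrict the $D$-coloring on $F$. So the sequence given by (c) can be carried out unchanged, and the claim follows.

The reduction checks (a) and (b), and outputs the instances on the components of $G[F]$. The sequences just constructed give the required bound on distances. For the last assertion, pair a $D$-coloring of the directed cycle with a fixed homomorphism to $\vec C_3$. Then $F$ is the whole cycle, and recoloring sequences in $H$ and in $D$ correspond exactly. \qed

\subsection{The proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Construct $T$ by Proposition~\ref{prop:rewriting}, $D$ as in Section~\ref{sec:D}, and $H$ by Theorem~\ref{thm:undirected}. All three constructions are effective. The first assertions of Theorems~\ref{thm:undirected}, \ref{thm:traces} and~\ref{thm:sync} give
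\[
\Recol(H)\preceq\Recolsm(D)\preceq\Sync(D)\preceq\Reach(T).
\]
Their second assertions, applied to the cycles $\vec C_{6L}$, give $\Reach(T)\preceq\Recol(H)$. Finally, $\Reach(T)$ is equivalent to $\Reach(\X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consequences}]
In each case we describe a succinct graph and apply Theorem~\ref{thm:main}. Strings that do not name a vertex are left isolated. The graph $H$ contains a triangle and is $3$-colorable, so two different $3$-colorings of a triangle yield a negative instance. Hence reductions to $\Recol(H)$ are many-one.

(1) For each input $x$, take two \emph{terminals} and one vertex for each candidate witness. Join the valid witnesses to both terminals. The terminals are connected if and only if $x\in L$. Two distinct vertices are connected if and only if they belong to the same $x$, each is a terminal or a valid witness, and $x\in L$.

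(2) Take a complete language for the class $\mathcal C=\Sigma_k^{\mathrm p}$ or $\Pi_k^{\mathrm p}$. It is defined by $k$ alternating quantifiers over strings $y_1,\dots,y_k$ of polynomial length, and a polynomial-time predicate $R$. We use the familiar translation into series-parallel networks. For each $(x,y_1,\dots,y_k)$, take two terminals and a third vertex, joined to both exactly when $R$ holds. Working outwards, compose these networks in parallel for an existential quantifier, and in series, in lexicographic order, for a universal one. The union over all $x$ is a succinct graph, and the outermost terminals are connected exactly when $x$ is in the language.

Given any two vertices, open up the at most $2k+2$ subnetworks that contain one of them as a non-terminal. Group the remaining subnetworks into maximal consecutive intervals, also splitting at the two vertices. This leaves $O(k)$ pieces, each meeting the rest only in its two terminals. For each piece, connectivity of its terminals is a predicate in $\mathcal C$. Connectivity of the two vertices is a monotone function of these predicates. So $\Reach(\X)$ is $\mathcal C$-complete, and $\mathcal C$ is closed under conjunctive reductions.

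(3) We use Ladner's theorem in the following form \cite[Theorem~1 and its proof]{Lad75}. Let $A\notin\cP$ be a decidable language. Then there is a set $K\subseteq\mathbb N$, with $m\in K$ decidable in time polynomial in $m$, such that $A_K=\{z\in A\mid |z|\in K\}$ is not in $\cP$ and $A$ is not polynomial-time Turing reducible to $A_K$.

Let $\X_0$ be a succinct graph encoding the $\PSPACE$-complete problem $\Recol(K_4)$ \cite{BC09}. Let $A$ consist of the concatenations $xy$ of connected strings $x$ and $y$. Keep only those edges of $\X_0$ whose endpoints have a length $k$ with $2k\in K$. The resulting succinct graph has a connectivity problem Turing equivalent to $A_K$. Applying Ladner's theorem repeatedly gives a strictly descending chain of such degrees outside $\cP$.

(4) Given a Turing machine $M$, keep the edges of $\X_0$ between strings of length $k$ exactly when $M$ halts within $k$ steps on the empty input. The corresponding graph $H$ is computable from $M$. If $M$ never halts, then $\Recol(H)$ is in $\cP$. If $M$ halts, then only finitely many edges have been removed, and $\Recol(H)$ is $\PSPACE$-complete.

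(5) Join two strings of length $k\geq1$ if they represent consecutive integers below $2^{\lfloor\log_2k\rfloor^2}$. The largest finite distance between strings of length $k$ is $k^{\Theta(\log k)}$. By the bound in Definition~\ref{def:reduction}, the reduction $\Recol(H)\preceq\Reach(\X)$ shows that finite recoloring distances are at most $n^{O(\log n)}$. The reverse reduction gives, for every $k$, an instance with $k^{O(1)}$ vertices and finite distance $k^{\Omega(\log k)}$. Adding isolated vertices gives the lower bound for all large $n$.
\end{proof}

\end{document}
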